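\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,cite}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\ii}{\mathrm i}
\newcommand{\e}{\mathrm e}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\cG}{\mathcal G}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fp}{\mathfrak p}

\begin{document}

\title{Long-time Asymptotic Behavior of the Defocusing NLS Equation with Slowly Decaying Initial Data}
\author{Claude}
\date{Autonomous unpublished manuscript}
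\maketitle

\begin{quote}
{\bfseries Abstract.} We determine the long-time behavior of the defocusing cubic Schr\"odinger equation on the line for data of any size that decay like $|x|^{-a}$, $0<a<1$. This range includes infinite mass and infinite energy. Using a weighted steepest descent estimate, we prove a scale-invariant $L^\infty$ bound with the sharp rate $t^{-a/(1+a)}$, which is faster than the linear rate $t^{-a/2}$. For data asymptotic to $A_\pm|x|^{-a}$, we then show that on the scale $x\sim t^{1/(1+a)}$ the solution is a modulated plane wave between two modulated elliptic waves. The modulation is self-similar, and is governed by an obstacle problem that depends only on $a$ and $|A_\pm|$.
\end{quote}

\section{Introduction}

The defocusing nonlinear Schr\"odinger (NLS) equation
\begin{equation}\label{NLS}
\ii q_t+q_{xx}-2|q|^2q=0,\qquad q(x,0)=q_0(x),\qquad x\in\R,
\end{equation}
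is a basic model of nonlinear optics and of Bose--Einstein condensation. Two of its properties matter here: it is completely integrable \cite{FT}, and it is invariant under the scaling $q\mapsto\lambda q(\lambda x,\lambda^2t)$. The scaling fixes the tail $|x|^{-1}$, which is also the borderline of classical scattering theory. We are concerned with the other side of this borderline, that is, with tails $|x|^{-a}$, $0<a<1$. Such data are never in $L^1$. Their mass is infinite if $a\le1/2$, and their energy is infinite if $a\le1/4$.

The Cauchy problem with infinite mass has been studied by many authors. Global solutions were constructed by Vargas and Vega \cite{VV}, by Dodson, Soffer and Spencer \cite{DSS} in $L^p$-based Sobolev spaces, and by Schippa \cite{Sch} in modulation spaces. Recently Klaus \cite{Kl} proved global well-posedness in $M^{\infty,1}(\R)$, and Kotani, Wang, Xu and Zhang \cite{KWXZ} constructed global flows without decay assumptions. Thus global existence for our data is known. The question is what the solutions do as $t\to\infty$.

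For rapidly decaying data the answer goes back to Zakharov and Manakov \cite{ZM}: the solution decays like $t^{-1/2}$, and differs from a linear wave by a logarithmic phase. This was justified by the nonlinear steepest descent method of Deift and Zhou \cite{DZ93,DIZ}, and extended to the weighted space $H^{1,1}$ in \cite{DZ03} and, by the $\bar\partial$ method, in \cite{DMM}. PDE proofs for small data are given in \cite{HN,IT}. All these results concern data in $L^1$. Chen \cite{Ch} has recently studied modified scattering for general $L^2$ data. That class contains our tails when $a>1/2$, but the region that determines the $L^\infty$ norm then carries a vanishing amount of mass, so it is invisible in $L^2$. For the KdV equation, Wigner--von Neumann and Coulomb tails of size $1/|x|$ are considered in \cite{Ry,KdV}.

A different picture appears for step-like data \cite{Je} and in the semiclassical limit. There the solution develops the dispersive shock waves of Gurevich and Pitaevskii \cite{GP}. They are described by the variational problem of Lax and Levermore \cite{LL}, adapted to \eqref{NLS} in \cite{JLM}, and by the $g$-function of Deift, Venakides and Zhou \cite{DVZ}. To our knowledge, neither the rate of decay nor the asymptotic profile has been known for power tails with $0<a<1$.

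In this paper we find both. The scales can be guessed as follows. At distance $L$ the amplitude of the data, and hence the speed of sound, is of order $L^{-a}$. By time $t$ the disturbance from the origin has therefore reached $L=t^{1/(1+a)}$, where the amplitude is $t^{-a/(1+a)}$. The difficulty is that the usual Riemann--Hilbert analysis breaks down on these scales. WKB theory predicts that the reflection coefficient satisfies $-\log(1-|r(k)|^2)\sim|k|^{1-1/a}$ as $k\to0$. Thus the resolvent bounds are exponentially large, and for $a\le1/2$ the integral that defines the conjugating function of \cite{DZ93} diverges.

Our first step is to replace the Riemann--Hilbert problem by one scalar identity for a squared eigenfunction. As in \cite{DZ93}, we split the reflection coefficient into an analytic part and a remainder. Our remainder is small only relative to the unknown, which may be exponentially large. We absorb it by means of a positive analytic weight (Lemma \ref{key}), and a rescaling argument then gives the decay. The second step is to find the exponential growth rate of the eigenfunctions. The logarithm of the norm of a transfer matrix is subharmonic, as in \cite{CS}, and we show that this forces the growth rate to solve an obstacle problem of Lax--Levermore type. The last step is to prove that local limits of the rescaled solution are reflectionless on the contact set and have no other spectrum. Identifying limit points by the reflectionless property is an idea from spectral theory, see Remling \cite{Re}.

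\subsection{Formulation of the spectral problem and the obstacle problem}

Equation \eqref{NLS} has the Lax pair
\begin{equation}\label{Lax}
\psi_x=(-\ii k\sigma_3+Q)\psi,\qquad
\psi_t=\big(-2\ii k^2\sigma_3+2kQ+\ii\sigma_3(Q_x-Q^2)\big)\psi,\qquad
Q=\begin{pmatrix}0&q\\ \bar q&0\end{pmatrix}.
\end{equation}
We always write $k=\xi+\ii\eta$ and $\theta=kx+2k^2t$. Schwartz data give global Schwartz solutions, for which \eqref{Lax} has the Jost solutions
\[
\psi_+=\e^{\ii\theta}m_+\begin{pmatrix}f_+\\1\end{pmatrix},\qquad
\psi_-=\e^{-\ii\theta}m_-\begin{pmatrix}1\\f_-\end{pmatrix},\qquad
(m_\pm,f_\pm)\to(1,0)\quad\text{as }x\to\pm\infty .
\]
Put $w=1-f_+f_-$ and $S_\pm=\log|m_\pm|$. The following properties are standard \cite{FT,DZ03}.

(i) $m_\pm$ and $f_\pm$ are analytic in $\C_+$ and continuous up to $\R$. As $k\to\infty$, we have $m_\pm\to1$, $f_+=q/(2\ii k)+O(k^{-2})$ and $f_-=-\bar q/(2\ii k)+O(k^{-2})$.

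(ii) $m_\pm\neq0$ and $|f_\pm|<1$ for $\eta\ge0$, and $|m_\pm|^2(1-|f_\pm|^2)=1$ on $\R$. Hence $S_\pm$ is the Poisson integral of its nonnegative boundary values.

(iii) The Wronskian $m_+m_-w$ is independent of $(x,t)$. So is the reflection coefficient $r(k)$, which satisfies $|r|<1$ and is defined by
\begin{equation}\label{scat}
(m_+m_-w)^{-1}\psi_-=\sigma_1\overline{\psi_+}+r\psi_+,\qquad k\in\R .
\end{equation}

(iv) Symmetry: replacing $q(x,t)$ by $q(-x,t)$ replaces $f_\pm(x,t;k)$ by $-\overline{f_\mp(-x,t;-\bar k)}$.

\medskip
Now fix $0<a<1$ and $A_\pm\in\C\setminus\{0\}$, and set
\[
\gamma=\frac a{1+a},\quad \beta=\frac{1-a}a,\quad
u(x)=A_\pm|x|^{-a}\ \ (\pm x>0),\quad
b_\pm=|A_\pm|^{1/a}\int_0^1\sqrt{s^{-2a}-1}\dd s .
\]
\textbf{Obstacle problem.} Given $y\in\R$, find a real function $h=h_y$ on $\C$ such that:

1. $h$ is continuous, even in $\eta$, harmonic in $\C\setminus\R$, and tends to $0$ at infinity.

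2. $-b_+|\xi|^{-\beta}\le h(\xi)\le b_-|\xi|^{-\beta}$ on $\R$. We denote by $\Sigma_+(y)$ and $\Sigma_-(y)$ the sets where the first and the second inequality, respectively, is an equality.

3. The function $H=h-|\eta|(y+4\xi)$ satisfies $\Delta H=2\mu(\xi)\delta(\eta)$, where $\mu$ is locally bounded, $\mu\ge0$ off $\Sigma_+(y)$ and $\mu\le0$ off $\Sigma_-(y)$.

\begin{proposition}\label{obst}
The obstacle problem has a unique solution, and $h_y(0)$ is strictly decreasing in $y$. Let $\Sigma(y)=\Sigma_+(y)\cup\Sigma_-(y)$. There are real numbers $y_-<y_+$ with the following properties.

(i) If $y_-<y<y_+$, then $\R\setminus\Sigma(y)=(e_1,e_2)$, where $e_1<0<e_2$ and
\begin{equation}\label{ends}
\int_{(e_1,e_2)\cap\R_\pm}|\xi|^{\beta-1}\big[y+(1+a)(2\xi+e_1+e_2)\big]\sqrt{(\xi-e_1)(e_2-\xi)}\dd\xi=\pm ab_\pm .
\end{equation}

(ii) Otherwise $\R\setminus\Sigma(y)=(e_1,e_2)\cup(e_3,e_4)$, where $e_1<e_2\le e_3<e_4$. Moreover, $e_2<e_3$ if $y\ne y_\pm$.
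\end{proposition}

\subsection{Main results}

Let $\mathcal X=\{q\in L^\infty(\R):q'\in L^2(\R)\}$ be the Zhidkov space, and put
\[
[q_0]_a=\sup_{X>0}X^a\int_{|x|>X}|q_0'(x)|\dd x .
\]
Our first result is a decay estimate that is sublinear in the data.

\begin{theorem}\label{decay}
Let $0<a<1$, and let $q_0\in\mathcal X$ tend to $0$ at infinity and satisfy $[q_0]_a<\infty$. Then the solution $q\in C(\R;\mathcal X)$ of \eqref{NLS} obeys
\begin{equation}\label{main}
\|q(\cdot,t)\|_{L^\infty}\le C_a\,[q_0]_a^{\frac1{1+a}}\,|t|^{-\frac a{1+a}},\qquad t\neq0,
\end{equation}
where $C_a$ depends only on $a$.
\end{theorem}

For the asymptotic profile we assume that $q_0\in\mathcal X$ tends to $0$ at infinity and that
\begin{equation}\label{tail}
\lim_{X\to\infty}X^a\int_{|x|>X}|q_0'(x)-u'(x)|\dd x=0 .
\end{equation}
We call $q_0$ \emph{exceptional} if the first equation of \eqref{Lax}, with $t=0$ and $k=0$, has a nonzero solution in $L^2(\R)$. For real data the solutions are spanned by $(1,\pm1)^T\exp(\pm\int q_0)$, so this happens exactly when $A_+A_-<0$.

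\begin{theorem}\label{profile}
Assume \eqref{tail}. Let $t_n\to\infty$ and $x_nt_n^{-1/(1+a)}\to y\in[-\infty,\infty]$. If $q_0$ is exceptional, exclude the value of $y$ (there is at most one) at which $h_y(0)=0$. Then a subsequence of
\[
z\mapsto t_n^{\gamma}\,q(x_n+t_n^{\gamma}z,\,t_n)
\]
converges locally uniformly, and every limit $v$ has the following form.\\
In Region I, $y_-<y<y_+$, there is a real constant $\phi_0$ such that
\begin{equation}\label{plane}
v(z)=\tfrac12(e_2-e_1)\,\e^{\ii\phi_0-\ii(e_1+e_2)z}.
\end{equation}
In Region II, $y\in\R\setminus(y_-,y_+)$, there is a constant $z_0$ such that
\begin{gather}
v''+\ii s_1v'-2|v|^2v-\big(2s_2-\tfrac12s_1^2\big)v=0,\label{ode}\\
|v(z)|^2=\rho_1+(\rho_2-\rho_1)\operatorname{sn}^2\Big(\sqrt{\rho_3-\rho_1}\,(z-z_0)\,\Big|\,\frac{\rho_2-\rho_1}{\rho_3-\rho_1}\Big).\label{sn}
\end{gather}
Here $s_j$ are the elementary symmetric functions of $e_1,\dots,e_4$, and
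\[
\rho_1=\tfrac14(e_1-e_2-e_3+e_4)^2,\quad
\rho_2=\tfrac14(e_1-e_2+e_3-e_4)^2,\quad
\rho_3=\tfrac14(e_1+e_2-e_3-e_4)^2 .
\]
If $e_2=e_3$, then $\operatorname{sn}=\tanh$ and $z_0=\infty$ is allowed.\\
In Region III, $y=\pm\infty$, we have $v=0$.
\end{theorem}

\begin{corollary}\label{cor}
Assume \eqref{tail}. Then $\liminf_{t\to\infty}t^\gamma\|q(\cdot,t)\|_{L^\infty}>0$. If $q_0$ is not exceptional, then
\[
\lim_{t\to\infty}t^\gamma\|q(\cdot,t)\|_{L^\infty}=\frac12\sup_{y\in\R}|\R\setminus\Sigma(y)| .
\]
If in addition $|A_+|=|A_-|=A$, then
\begin{equation}\label{center}
\lim_{t\to\infty}t^\gamma|q(0,t)|=A^{\frac1{1+a}}\bigg(\frac{\beta\,\Gamma(\frac\beta2)^2}{4\,\Gamma(\frac{\beta+1}2)^2}\bigg)^{\gamma}.
\end{equation}
\end{corollary}

\begin{remark}
For example, $q_0=(1+x^2)^{-1/4}$ gives $|q(0,t)|=(1+o(1))(\pi/4t)^{1/3}$, whereas the linear solution has size $t^{-1/4}$. The excluded value of $y$ cannot be dropped: odd data give $q(0,t)=0$, although $y=0$ lies in Region I. We do not determine the constants $\phi_0$ and $z_0$, nor a rate of convergence.
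\end{remark}

{\bf Notations.} The Pauli matrices are $\sigma_1=\big(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\big)$ and $\sigma_3=\big(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\big)$. The Poisson integral in $\C_+$ is denoted by $P[\cdot]$, and $F^*(k)=\overline{F(\bar k)}$. The positive constants $C$ and $c_1$ may change from line to line.

Section 2 collects estimates for the Jost solutions. Section 3 proves Theorem \ref{decay}, together with the vanishing result needed in Region III. Section 4 proves Theorem \ref{profile} and Corollary \ref{cor}. The obstacle problem is analyzed in Appendix A, and the limiting spectral problem is solved in Appendix B.

\section{Estimates for the Jost solutions}

In this section $q$ is a Schwartz solution.

\subsection{Basic identities}

Define
\[
D=\frac{1+f_+f_-}{w}=\frac2w-1,\qquad g_\pm=\frac{f_\pm}w,\qquad
\cG=\begin{pmatrix}D&-2g_+\\2g_-&-D\end{pmatrix}.
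\]
Then $\cG\psi_\pm=\mp\psi_\pm$ and $D^2-4g_+g_-=1$. From \eqref{Lax},
\begin{equation}\label{ric}
\partial_xf_+=-2\ii kf_++q-\bar qf_+^2,\qquad \partial_x\log m_+=\bar qf_+,\qquad \partial_xg_+=-2\ii kg_++qD .
\end{equation}
For real $k$, put $Z=r\e^{2\ii\theta}m_+^2$ and $J=g_+-\overline{g_-}$. The two components of \eqref{scat} read
\begin{equation}\label{id}
1/w=|m_+|^2+Zf_+,\qquad g_-=|m_+|^2\overline{f_+}+Z .
\end{equation}
Consequently
\begin{equation}\label{JD}
J=Zf_+^2-\overline Z,\qquad \im D=2\im(Zf_+).
\end{equation}
Cauchy's theorem and property (i) give the trace formula
\begin{equation}\label{trace}
q(x,t)=-\frac1\pi\int_\R J(x,t;k)\dd k .
\end{equation}

We shall compare the point $(x,t)$ with a base point $(X,0)$. Values at the base point carry the superscript $0$. Let $E=\e^{\ii(\theta-kX)}m_+/m_+^0$ be the ratio of the second components of $\psi_+$ at the two points. By properties (ii) and (iii),
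\begin{equation}\label{logE}
\log|E|+\eta(x-X+4t\xi)=P[S_+-S_+^0]=P[S_-^0-S_-]+\log|w^0/w| .
\end{equation}
Since $Z=Z^0E^2$, the second identity in \eqref{id} at the base point yields
\begin{equation}\label{split}
Z=\big(g_-^0-|m_+^0|^2\overline{f_+^0}\,\big)E^2,\qquad |m_+^0E|=|m_+|,\qquad k\in\R .
\end{equation}

\begin{lemma}\label{wlem}
If $\|q(\cdot,t)\|_{L^\infty}\le M$, then $|f_\pm|\le M/\eta$ and $|w|^{-1}\le3(1+M/\eta)$ in $\C_+$.
\end{lemma}
\begin{proof}
By \eqref{ric}, $f_+(x)=-\int_x^\infty\e^{2\ii k(s-x)}(q-\bar qf_+^2)\dd s$. This and the symmetry give the first bound. Hence $|w|\ge3/4$ for $\eta\ge2M$. The function $F=1/w$ has positive real part, so $|F'|\le|F|/\eta$ by the Schwarz--Pick lemma. Thus $\eta|F|$ is nondecreasing in $\eta$, which gives the second bound.
\end{proof}

We also need the Weyl discs. Solutions of the $x$-equation satisfy $(|\psi_1|^2-|\psi_2|^2)_x=2\eta|\psi|^2$. Let $\eta>0$ and $x'>x$. The transfer matrix maps the values $|\psi_1/\psi_2|\le1$ at $x'$ onto a subdisc of the unit disc at $x$, of radius
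\begin{equation}\label{weyl}
\frac1{|\phi_1(x')|^2-|\phi_2(x')|^2}=\Big(1+2\eta\int_x^{x'}|\phi|^2\Big)^{-1}.
\end{equation}
Here $\phi$ is the solution with $\phi(x)=(1,0)^T$, and $|\phi|\ge1$ on $[x,x']$. These discs shrink to $f_+(x)$ as $x'\to\infty$, uniformly in the potential, and similarly for $f_-$. So the \emph{Weyl functions} $f_\pm$ are defined for every locally bounded potential. They converge locally uniformly in $(x,k)\in\R\times\C_+$ when the potentials converge weak-$*$ in $L^\infty$ on compact sets.

Finally, we record two elementary facts.

(F1) Let $F$ be analytic in a disc of radius $2\ell$ with real center, and let $|F|\le|\eta|^{-j}$. Then $|F|\le C_j\ell^{-j}$ in the concentric disc of radius $\ell$. This is the sub-mean value inequality for $\log|F|$.

(F2) Let $F_n$ be analytic in $\C_+$, with $|F_n|\le C(1+1/\eta)$ and $F_n\to F$ locally uniformly. Then the boundary values converge as distributions, uniformly on bounded sets of test functions. Indeed, by Stokes' formula $\int\varphi F_n\dd\xi=2\ii\iint_{\C_+}F_n\,\bar\partial\tilde\varphi\dd\xi\dd\eta$, where $\tilde\varphi$ is a compactly supported extension of $\varphi$ with $\bar\partial\tilde\varphi=O(\eta)$.

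\subsection{Estimates at the initial time}

\begin{lemma}\label{init}
Let $[q_0]_a\le K$. For $\eta\ge0$, $k\ne0$, with constants depending only on $a$:

(i) $|f_\pm(\pm X,0;k)|\le CKX^{-a}|k|^{-1}$ for $X>0$.

(ii) $|f_\pm(x,0;k)|\le CK|k|^{a-1}$ for all $x$, and $|r(k)|\le CK|k|^{a-1}$ for real $k$.

(iii) $S_\pm(x,0;k)\le C(1+K^{1/a}|k|^{-\beta})$ for all $x$ and real $k$.
\end{lemma}
\begin{proof}
By symmetry we treat the plus sign. Note that $|q_0(x)|\le K|x|^{-a}$. Given $Y$ with $2KY^{-a}\le|k|$, use a smooth cutoff to write $q_0=q_1+q_2$, where $q_1=0$ for $|x|\le Y$ and $q_2=0$ for $|x|\ge2Y$. Then
\[
|q_1|\le KY^{-a}\le|k|/2,\qquad \|q_1'\|_{L^1}\le CKY^{-a},\qquad \|q_2\|_{L^1}\le CKY^{1-a}.
\]
Let $\omega=\sqrt{k^2-|q_1|^2}$ be the branch asymptotic to $k$, so that $\im\omega\ge0$. The matrix $V=I+\sigma_3Q_1/(\ii(k+\omega))$ satisfies $V^{-1}(-\ii k\sigma_3+Q_1)V=-\ii\omega\sigma_3$. Write $\psi_+=\exp\big(\ii kx-\ii\int_x^\infty(\omega-k)\big)V\phi$. Then
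\begin{equation}\label{volt}
\phi(x)=\begin{pmatrix}0\\1\end{pmatrix}-\int_x^\infty\begin{pmatrix}\e^{2\ii\int_x^s\omega}&0\\0&1\end{pmatrix}B(s)\phi(s)\dd s,\qquad B=V^{-1}(Q_2V-V').
\end{equation}
Here $\|B\|\le C(|q_2|+|q_1'|/|k|)$, and $|\phi(x)-(0,1)^T|\le\exp(\int_x^\infty\|B\|)-1$.

In (i) and (ii) we may assume that the right side is small, since $|f_+|<1$. Take $Y=X/2$ for (i) and $Y=1/|k|$ for (ii). The bound for $r$ follows because $|r|=\lim_{x\to+\infty}|f_-|$ by \eqref{id}. For (iii) take $Y=(2K/|k|)^{1/a}$. Then $\omega$ is real and $\|B\|_{L^1}\le C(1+K^{1/a}|k|^{-\beta})$.
\end{proof}

\subsection{A flux estimate}

Fix $C_0\ge1$, and let $T>0$ and $0<\kappa\le C_0$. We call a Schwartz solution \emph{$(T,\kappa)$-normalized} if
\[
[q_0]_a\le\kappa T^a,\qquad \|q(\cdot,t)\|_{L^\infty}\le C_0(T/t)^\gamma\quad\text{for }0<t\le T .
\]
Constants may now depend on $a$ and $C_0$, but not on $T$ or $\kappa$. The next bound replaces Lemma \ref{init}(iii) near $k=0$.

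\begin{lemma}\label{flux}
For a $(T,\kappa)$-normalized solution and real $k$,
\[
|S_\pm(x,T;k)-S_\pm(X,0;k)|\le C\big(1+T(1+|k|)+T^a(|x|+|X|)^{1-a}\big).
\]
\end{lemma}
\begin{proof}
By \eqref{Lax} and \eqref{ric},
\[
\partial_t\log m_+=2k\bar qf_+-\ii\bar q_xf_++\ii|q|^2=-\ii(\bar qf_+)_x+4k\bar qf_++2\ii|q|^2-\ii\bar q^2f_+^2 .
\]
Average over $[x,x+1]$ with a smooth compactly supported weight, and integrate over $0<t<T$. Since $2\gamma<1$, the average of $S_+$ changes by at most $CT(1+|k|)$. Moreover, $|\partial_xS_+|\le|q|$. So the average differs from $S_+(x,T)$ by at most $C_0$ at time $T$, and from $S_+(X,0)$ by at most $CT^a(1+|x|+|X|)^{1-a}$ at time $0$. The case of $S_-$ is symmetric.
\end{proof}

\section{Uniform decay of the solution}

\subsection{Contour deformation with an analytic weight}

We say that $\varphi\in C^2(\R)$ is \emph{adapted to} $(c,\ell)$ if it is supported in $[c-\ell/4,c+\ell/4]$ and $|\varphi|+\ell^2|\varphi''|\le1$.

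\begin{lemma}\label{key}
Let $\cI=[c-\ell,c+\ell]$ and $\Omega=\cI+\ii[0,\ell/2]$. Let $N\ge1$, $\delta\le1/2$, $\alpha\le C_1$, and let $q$ be a Schwartz solution with $\|q(\cdot,t)\|_{L^\infty}\le C_1\ell$. Suppose that $G$ is continuous on $\Omega$, analytic inside, and that at the point $(x,t)$
\[
|G|\le\alpha\Big(\frac\ell\eta\Big)^2\exp\Big(\frac N8-\frac{N\eta}\ell\Big)\ \text{ in }\Omega,\qquad
|Z-G|\le\delta|m_+|^2\ \text{ and }\ |r|\le\alpha\ \text{ on }\cI .
\]
Then for every $\varphi$ adapted to $(c,\ell)$, with $C$ depending only on $C_1$,
\[
\Big|\int\varphi J\dd k\Big|+\Big|\int\varphi\im D\dd k\Big|\le C\ell\Big(\delta+\frac\alpha N\Big).
\]
\end{lemma}
\begin{proof}
By an affine change of the variable $k$ we may take $c=0$, $\ell=1$. Let $\mathcal K(k)=(N/\pi)^{1/2}\e^{-Nk^2}$. For $\varphi_1$ supported in $[-\frac12,\frac12]$ with $|\varphi_1|\le2$, define the entire function
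\[
\mathcal A\varphi_1(k)=(1-k^2)^2(\varphi_1*\mathcal K)(k).
\]
On the top side of $\Omega$ we have $|\mathcal A\varphi_1|\le C\e^{N/4}$. On the vertical sides, $|\mathcal A\varphi_1|\le C\eta^2\e^{N\eta^2-N/4}$. Deforming $\cI$ to these three sides gives
\begin{equation}\label{deform}
\Big|\int_\cI(\mathcal A\varphi_1)\,Gf_+^j\dd k\Big|\le C\alpha\e^{-N/8},\qquad j=0,1,2 .
\end{equation}

Let $\chi=\mathcal A\mathbf 1_{[-1/2,1/2]}$. It lies between $0$ and $1$ on $\cI$, and $\chi\ge c_1$ on $[-\frac12,\frac12]$. By \eqref{id},
\[
|m_+|^2\le\re(1/w)-\re(Gf_+)+\tfrac12|m_+|^2\quad\text{on }\cI .
\]
The function $\re(1/w)$ is positive and harmonic. Hence $\int_\cI\re(1/w)\le2\pi/|w(\ii)|\le C$ by Lemma \ref{wlem}. Multiplying by $\chi$ and using \eqref{deform}, we obtain
\begin{equation}\label{L2}
\int_\cI\chi|m_+|^2\dd k\le C .
\end{equation}

Now put $\varphi_2=\mathcal A\big(\varphi/(1-k^2)^2\big)$. We claim that $|\varphi-\varphi_2|\le C\chi/N$ on $\cI$. For $|k|\le\frac12$ this is Taylor's formula. For $k\ge\frac12$ we have $\varphi(k)=0$, and $\mathcal K(k-s)\le\e^{-N/16}\mathcal K(k-s-\frac14)$ when $|s|\le\frac14$. So $|\varphi_2|\le C\e^{-N/16}\chi$ there. The case $k\le-\frac12$ is the same. In particular $|\varphi_2|\le C\chi$ on $\cI$.

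Write $\varphi Z=(\varphi-\varphi_2)Z+\varphi_2(Z-G)+\varphi_2G$. Since $|Z|\le\alpha|m_+|^2$, estimates \eqref{deform} and \eqref{L2} give $|\int\varphi Zf_+^j|\le C(\alpha/N+\delta)$ for $j=0,1,2$. We conclude by \eqref{JD}.
\end{proof}

\subsection{Estimates away from the origin and the stationary point}

Let $k_0=-x/(4T)$ be the stationary point of $\theta$ at $(x,T)$, and let $a_0=\min(a,1-a)$.

\begin{proposition}\label{nonstat}
For each $\ell_0>0$ there are $\varepsilon_0>0$ and $C$ with the following property. Let $q$ be $(T,\kappa)$-normalized, $c\in\R$, $d=|c-k_0|$ and $\ell=\frac14\min(|c|,d)$. If $\ell\ge\ell_0$ and $\kappa(|c|+d)^{-a_0}\le\varepsilon_0$, then at $(x,T)$, for every $\varphi$ adapted to $(c,\ell)$,
\begin{equation}\label{ns}
\Big|\int\varphi J\dd k\Big|+\Big|\int\varphi\im D\dd k\Big|\le C\kappa\Big(\frac\ell{|c|}\Big)^{1-a}d^{-a}\le C\kappa\ell^{-a}.
\end{equation}
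\end{proposition}
\begin{proof}
By symmetry assume $c>k_0$. Since $|c|,d\ge4\ell_0$,
\begin{equation}\label{small}
\kappa|c|^{-p}d^{-p'}\le C\varepsilon_0\qquad\text{for fixed }p,p'\ge a_0 .
\end{equation}
Put $N=Td\ell$. We shall choose a large constant $N_0$ first, and then $\varepsilon_0$.

Suppose $N\le N_0$. By Lemma \ref{init}(ii), on $\cI$ we have
\[
|r|\le C\kappa T^a|c|^{a-1}\le CN_0^a\kappa|c|^{a-1}(d\ell)^{-a}.
\]
This is at most $1/2$ by \eqref{small}. Lemma \ref{key}, with $G=0$, $\alpha=\delta=\sup_\cI|r|$ and $1$ in place of $N$, gives \eqref{ns}.

Suppose $N\ge N_0$. Take the base point $X=Td$ and $G=g_-^0E^2$. By \eqref{split} and Lemma \ref{init}(i), $|Z-G|\le\delta|m_+|^2$ on $\cI$ with $\delta=C\kappa d^{-a}/|c|\le1/2$. In $\Omega$ we have $x-X+4T\xi\ge2Td$. So \eqref{logE} and Lemmas \ref{wlem} and \ref{init}(ii) give
\begin{equation}\label{Gb}
|G|\le\frac{|f_-^0w^0|}{|w|^2}\,\e^{-4Td\eta+2P[S_-^0-S_-]}\le\alpha\Big(\frac\ell\eta\Big)^2\e^{-4Td\eta+2P[S_-^0-S_-]},
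\end{equation}
where $\alpha=C\min(1,\kappa T^a|c|^{a-1})$. Also $|r|\le\alpha$ on $\cI$.

It remains to bound the Poisson integral. Since $S_-\ge0$, Lemma \ref{init}(iii) gives the first two of the bounds
\[
(S_-^0-S_-)(s)\le C+CT\cdot\begin{cases}\kappa|c|^{-\beta},&|s|\ge|c|/2,\\ \kappa,&|s|\ge\kappa,\\ (|c|+d)^{1-a},&|s|\le\kappa.\end{cases}
\]
The third is Lemma \ref{flux}, because $|x|\le4T(|c|+d)$. For $k\in\Omega$ and $|s|\le|c|/2$, the Poisson kernel is at most $C\eta/c^2$. Therefore
\[
P[S_-^0-S_-]\le C+C\kappa T|c|^{-\beta}+C\kappa T\eta\,\frac{(|c|+d)^{1-a}}{|c|}\le C+C\varepsilon_0N+C\varepsilon_0Td\eta .
\]
In the last step we used \eqref{small} and $|c|+d\le C|c|d$. For large $N_0$ and small $\varepsilon_0$, the exponent in \eqref{Gb} is thus at most $N/8-N\eta/\ell$. Lemma \ref{key} now gives \eqref{ns}, since $\alpha/N\le\alpha N^{-a}\le C\kappa|c|^{a-1}(d\ell)^{-a}$.
\end{proof}

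Fix $\chi_0\in C_c^\infty(\R)$ equal to $1$ on $[-8,8]$, and for $\Lambda\ge1$ set
\[
\chi_\Lambda(k)=1-\big(1-\chi_0(k/\Lambda)\big)\big(1-\chi_0((k-k_0)/\Lambda)\big).
\]
A Whitney partition of $\R\setminus\{0,k_0\}$ writes $1-\chi_\Lambda$ as a sum of bounded multiples of functions adapted to pairs $(c_j,\ell_j)$. Here $\ell_j=\frac14\operatorname{dist}(c_j,\{0,k_0\})\ge\Lambda$, and each dyadic interval contains boundedly many $\ell_j$. For $\Lambda\ge\Lambda_0(a,C_0)$, Proposition \ref{nonstat} with $\ell_0=1$ applies to every term. By \eqref{trace}, every normalized solution therefore satisfies
\begin{equation}\label{local}
\Big|q(x,T)+\frac1\pi\int\chi_\Lambda J\dd k\Big|\le C\Lambda^{-a},\qquad\Lambda\ge\Lambda_0 .
\end{equation}

\begin{proposition}\label{vanish}
Let $q_n$ be $(T_n,\kappa_n)$-normalized. If $\kappa_n\to0$ or $|x_n|/T_n\to\infty$, then $q_n(x_n,T_n)\to0$.
\end{proposition}
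\begin{proof}
It suffices to prove this along a subsequence. Let $c_n=0$ for all $n$, or $c_n=k_{0,n}$ for all $n$. We may assume that $f_{\pm,n}(x_n,T_n;c_n+\cdot)$ converge locally uniformly in $\C_+$, and that $k_{0,n}$ converges in $[-\infty,\infty]$. The sets $\{0,k_{0,n}\}-c_n$ then have at most two finite limit points.

Let $k_1$ be any other real point, and take $c=c_n+k_1$ in Proposition \ref{nonstat}. For large $n$, $\ell$ is bounded above and below. Moreover, either $\kappa_n\to0$ or $|c|+d\ge|k_{0,n}|\to\infty$. So the proposition applies, and the middle term of \eqref{ns} tends to $0$. By (F2), the limit functions satisfy $J=\im D=0$ near $k_1$. Lemma \ref{poly} with $\nu=0$ shows that the limits of $g_\pm$ vanish identically.

By (F2) again, $J_n(c_n+\cdot)\to0$ as distributions on all of $\R$, for both choices of $c_n$. Hence $\int\chi_\Lambda J_n\to0$ for each fixed $\Lambda$. Let $\Lambda\to\infty$ in \eqref{local}.
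\end{proof}

\subsection{Rescaling and global approximation}

\begin{proof}[Proof of Theorem \ref{decay}]
By time reversal we take $t>0$. Suppose that \eqref{main} fails for Schwartz solutions. Then there are such solutions $q_n$ and times $\tau_n$ with
\[
M_n=[q_n(\cdot,0)]_a^{-1/(1+a)}\max_{x\in\R,\ 0\le t\le\tau_n}t^\gamma|q_n(x,t)|\to\infty .
\]
Let the maximum be attained at $(x_n,T_n)$. The quantity $M_n$ is invariant under scaling, so we may assume $|q_n(x_n,T_n)|=1$. Then $q_n$ is $(T_n,\kappa_n)$-normalized with $C_0=1$ and $\kappa_n=M_n^{-1-a}\to0$. This contradicts Proposition \ref{vanish}.

For general data, recall that $\e^{\ii t\partial_x^2}$ is a strongly continuous group on the Banach algebra $\mathcal X$ \cite{Ga}. Hence \eqref{NLS} has a unique maximal solution in $\mathcal X$. It depends continuously on the data on compact time intervals, and it continues as long as its norm stays bounded. By cutting off and mollifying, we find
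\begin{equation}\label{approx}
q_0^{(n)}\in C_c^\infty,\qquad \|(q_0^{(n)}-q_0)'\|_{L^1\cap L^2}\to0,\qquad [q_0^{(n)}]_a\le C[q_0]_a .
\end{equation}
Then $q_0^{(n)}\to q_0$ in $\mathcal X$, so \eqref{main} holds on the interval of existence. Since $2\gamma<1$, the estimate $\|q_x(t)\|_{L^2}\le\|q_0'\|_{L^2}\exp(6\int_0^t\|q\|_{L^\infty}^2)$ shows that this interval is $\R$.
\end{proof}

\section{Asymptotics in Regions I, II and III}

\subsection{Scaling transform}

Assume \eqref{tail}, and let $t_n,x_n,y$ be as in Theorem \ref{profile}. Omitting the index $n$ on the scales, put
\[
\lambda=t_n^{-\gamma},\qquad L=t_n^{1/(1+a)},\qquad T=\lambda L=\lambda^2t_n\to\infty,\qquad y_n=x_n/L .
\]
By \eqref{approx} we can choose Schwartz solutions $q^{(n)}$ with $[q_0^{(n)}]_a\le C$ and
\begin{equation}\label{close}
\|(q_0^{(n)}-q_0)'\|_{L^1}+\|q^{(n)}(\cdot,t_n)-q(\cdot,t_n)\|_{L^\infty}=o(\lambda).
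\end{equation}
Let $q_n(x,t)=\lambda^{-1}q^{(n)}(x/\lambda,t/\lambda^2)$. We must find the limits of $q_n(Ty_n+z,T)$. By Theorem \ref{decay}, $q_n$ is $(T,C_0)$-normalized for a fixed $C_0$. Thus Proposition \ref{vanish} settles Region III, and from now on $y$ is finite.

The functions $u_n(s)=q_n(Ts,0)$ satisfy
\begin{equation}\label{un}
|u_n(s)|\le C|s|^{-a},\qquad\int_{|s|>Y}|u_n'-u'|\dd s\to0\quad\text{for every }Y>0 .
\end{equation}
Below, functions without a superscript belong to $q_n$ at $(Ty_n,T)$. The superscript $Y$ refers to the base point $(TY,0)$, and $E_Y$ is the corresponding ratio $E$. Since $\|u_n\|_{L^\infty}\le C/\lambda\le T^C$, Lemma \ref{wlem} gives
\begin{equation}\label{wb}
|w|^{-1}\le C(1+1/\eta),\qquad |w^Y|^{-1}\le T^C(1+1/\eta).
\end{equation}

Let $\omega(s,k)=\sqrt{k^2-|u(s)|^2}$ be asymptotic to $k$, and define the continuous function
\[
p_Y(k)=-\int_0^Y|\im\omega(s,k)|\dd s,\qquad Y\in\R,\ k\in\C .
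\]
Note that $|\im\omega|\ge|\eta|$. For real $\xi$, let $\mathcal B(\xi)=\{s:|u(s)|>|\xi|\}$, an open interval containing $0$. As $Y$ runs through $\mathcal B(\xi)$, the value $p_Y(\xi)$ decreases from $b_-|\xi|^{-\beta}$ to $-b_+|\xi|^{-\beta}$. It is constant on each side of $\mathcal B(\xi)$. Furthermore,
\[
\Delta p_Y=2\mu_Y(\xi)\delta(\eta),\qquad
\mu_Y(\xi)=-\int_0^Y\frac{|\xi|\,\mathbf 1_{s\notin\mathcal B(\xi)}}{\sqrt{\xi^2-|u(s)|^2}}\dd s .
\]
The density $\mu_Y(\xi)$ is continuous in $(Y,\xi)$ and vanishes for $Y\in\mathcal B(\xi)$.

\begin{lemma}\label{wkb}
(i) $T^{-1}\log|E_0/E_Y|\to p_Y$ locally uniformly in $\C_+$.

(ii) For $Y>0$, we have $f_+^Y\to u(Y)/(\ii(k+\omega(Y,k)))$ uniformly on compact sets of real $k$ with $|k|>|u(Y)|$.
\end{lemma}
\begin{proof}
For $s\ne0$, the potentials $q_n(Ts+\cdot,0)$ tend locally uniformly to the constant $u(s)$. So for $k\in\C_+$, $f_+^s$ tends to the Weyl function $u/(\ii(k+\omega))$ of that constant. By \eqref{ric} and dominated convergence,
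\[
T^{-1}\log|E_0/E_Y|=\re\int_0^Y(\ii k+\overline{u_n}f_+^s)\dd s\to\re\int_0^Y\ii\omega\dd s=p_Y .
\]

For (ii), use \eqref{volt} on $x\ge TY$ with $q_1=q_n(\cdot,0)$ and $q_2=0$, in the variable $s=x/T$. The function $\omega_n=\sqrt{k^2-|u_n|^2}$ is real, bounded away from $0$, and of uniformly bounded variation. By \eqref{un}, the coefficient $B$ converges in $L^1(Y,\infty)$ to a smooth matrix. Hence $\phi$ is bounded, and $\phi_2$ has uniformly bounded variation. Approximate the limit of $B_{12}$ in $L^1$ by smooth functions of bounded support, and integrate by parts. This shows that
\[
\sup_{s\ge Y}\Big|\int_s^\infty\e^{2\ii T\int_s^{s'}\omega_n}B_{12}\phi_2\dd s'\Big|\to0 .
\]
Gronwall's inequality gives $\phi_1\to0$. All bounds are uniform in $k$. Since $|V\phi|=|\psi_+|\ge1$, the direction of $\psi_+$ tends to that of the second column of $V$.
\end{proof}

\subsection{Derivation of the obstacle problem}

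Let $U_Y(k)$ be the transfer matrix of \eqref{Lax} from $(TY,0)$ to $(Ty_n,T)$. It is entire, has determinant $1$, and satisfies
\begin{equation}\label{sym}
U_Y(\bar k)=\sigma_1\overline{U_Y(k)}\sigma_1 .
\end{equation}

\begin{proposition}\label{growth}
For every $y\in\R$, $T^{-1}\log|E_Y|\to H-p_Y$ locally uniformly in $\C_+$, where $H=h-|\eta|(y+4\xi)$ and $h$ solves the obstacle problem. Moreover, uniformly on compact subsets of $\C$ and of $\overline{\C_+}$, respectively,
\begin{equation}\label{hart}
T^{-1}\log\|U_Y\|\le|H-p_Y|+o(1),\qquad T^{-1}\log|E_Y|\le|H-p_Y|+o(1).
\end{equation}
\end{proposition}
\begin{proof}
The obstacle problem has at most one solution (Appendix A), so we may pass to subsequences.

\emph{Step 1: compactness.} Use Lemma \ref{flux} for $|s|\le1$, and Lemma \ref{init}(iii) with $S_\pm\ge0$ for $|s|\ge1$. They give $(S_\pm^Y-S_\pm)(s)\le C+CT(1+|s|)^{-\beta}$. By the two formulas in \eqref{logE} and by \eqref{wb},
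\begin{equation}\label{two}
\big|T^{-1}\log|E_Y|+\eta(y_n-Y+4\xi)\big|\le CP[(1+|s|)^{-\beta}]+CT^{-1}\log(2+1/\eta).
\end{equation}
So along a subsequence $T^{-1}\log|E_0|\to H=h-\eta(y+4\xi)$ in $\C_+$. Here $h$ is bounded, harmonic, and tends to $0$ at infinity. By Lemma \ref{wkb}(i), $T^{-1}\log|E_Y|\to H-p_Y$ for every $Y$. Extend $h$ and $H$ evenly.

\emph{Step 2: subharmonicity.} Testing on $\psi_\pm$ shows that
\[
U_Y=\frac{E_Y}{w^Y}\begin{pmatrix}f_+\\1\end{pmatrix}(-f_-^Y,\ 1)+\frac1{E_Yw}\begin{pmatrix}1\\f_-\end{pmatrix}(1,\ -f_+^Y).
\]
Also $U_Y(f_+^Y,1)^T=E_Y(f_+,1)^T$ and $\|U_Y^{-1}\|=\|U_Y\|$. Hence
\begin{equation}\label{UE}
\big|\log|E_Y|\big|-1\le\log\|U_Y\|\le\big|\log|E_Y|\big|+C\log\big(T(1+1/\eta)\big).
\end{equation}
By \eqref{sym}, \eqref{two} and dominated convergence, the subharmonic functions $T^{-1}\log\|U_Y\|$ tend to $|H-p_Y|$ in $L^1_{\rm loc}(\C)$. Therefore
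\begin{equation}\label{entropy}
\Delta|H-p_Y|\ge0\quad\text{in }\C,\qquad\text{for every }Y\in\R .
\end{equation}

\emph{Step 3: the obstacles.} We claim that each real point $k_1$ has a neighborhood in which $p_Y\le H\le p_{-Y}$ for all large $Y$. For $k_1=0$ this holds because $H$ is locally bounded and $p_{\pm Y}(0)\to\mp\infty$. Let $k_1\ne0$. For a large $Y_1$, Lemma \ref{init}(i) gives $S_+^{Y_1}(s)\le1$ when $|s|\ge|k_1|/2$. The first formula in \eqref{logE} then shows that, for $k\in\C_+$ near $k_1$,
\[
H-p_{Y_1}\ge-\eta(y-Y_1+4\xi)-CP[\mathbf 1_{|s|\le|k_1|/2}]\ge-C\eta .
\]
Since $p_{Y_1}-p_Y\ge(Y-Y_1)\eta$, we get $H\ge p_Y$ for large $Y$. The upper bound follows in the same way from the second formula in \eqref{logE}.

The claim and \eqref{entropy} give $\Delta p_Y\le\Delta H\le\Delta p_{-Y}$ near $k_1$. So $\Delta H=2\mu\,\delta(\eta)$ with $\mu$ locally bounded, and $H$ is continuous across $\R$. The claim also gives condition 2 of the obstacle problem. Since $|H-p_Y|$ is now continuous, \eqref{hart} follows from the sub-mean value inequality and \eqref{UE}.

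\emph{Step 4: the sign of $\mu$.} If $k_1\notin\Sigma_+$, choose $Y\in\mathcal B(k_1)$ with $p_Y(k_1)<h(k_1)$. Near $k_1$ the function $p_Y$ is harmonic and $H-p_Y>0$. So \eqref{entropy} gives $\mu\ge0$ there. In the same way $\mu\le0$ off $\Sigma_-$.
\end{proof}

\subsection{Analysis on the contact set}

Suppose that $f_\pm$ converge locally uniformly in $\C_+$ as $n\to\infty$. We classify real points by the behavior of the limits of $D$ and $g_\pm$. A point is of \emph{band type} if near it $\im D=0$ and $g_+=\overline{g_-}$ as distributions. It is of \emph{gap type} if $D$ and $g_\pm$ continue analytically across it, with $\re D=0$ and $g_+=-\overline{g_-}$ on the real axis nearby.

\begin{proposition}\label{band}
Every point of $\Sigma(y)$ outside a discrete set is of band type.
\end{proposition}
\begin{proof}
The reflection $x\mapsto-x$ interchanges $A_\pm$, and replaces $y$ by $-y$ and $h(k)$ by $-h(-\bar k)$. So it suffices to treat $\Sigma_+$. By Appendix A, outside a discrete set each $k_1\in\Sigma_+$ is an interior point with $\mu(k_1)<0$.

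Take $Y$ slightly to the right of $\mathcal B(k_1)$, so that $\mu(k_1)<\mu_Y(k_1)$. The function $H-p_Y$ is harmonic in $\C_+$ and vanishes on a real neighborhood of $k_1$. Its normal derivative at $k_1$ is negative. Hence there are $\ell,\varepsilon>0$ such that
\[
-C\eta\le H-p_Y\le-\varepsilon\eta\quad\text{in }\Omega=[k_1-\ell,k_1+\ell]+\ii[0,\ell/2],
\]
and $|\xi|>|u(Y)|$ in $\Omega$. Use \eqref{hart} for small $\eta$, and locally uniform convergence elsewhere. This gives $T^{-1}\log|E_Y|\le-\varepsilon\eta+o(1)$ uniformly in $\Omega$.

Put $F(k)=\ii\overline{u(Y)}/(2\omega(Y,k))$ and $G=(g_-^Y-F)E_Y^2$. By Lemma \ref{wkb}(ii),
\[
|m_+^Y|^2\overline{f_+^Y}=\frac{\overline{f_+^Y}}{1-|f_+^Y|^2}\to F\quad\text{uniformly on }\Omega\cap\R .
\]
So \eqref{split} gives $|Z-G|\le o(1)|m_+|^2$ there. By \eqref{wb}, $|G|\le\eta^{-1}\exp(o(T)-2\varepsilon T\eta)$ in $\Omega$. For large $n$, Lemma \ref{key} applies with $N=2\varepsilon T\ell$, $\alpha=1$ and $\delta=o(1)$. Thus $J$ and $\im D$ tend to $0$ as distributions near $k_1$, and (F2) finishes the proof.
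\end{proof}

\subsection{Analysis in the gaps}

\begin{proposition}\label{gap}
Suppose that $q_0$ is not exceptional or that $h_y(0)\ne0$. Then every $k_1\in\R\setminus\Sigma(y)$ is of gap type.
\end{proposition}
\begin{proof}
Since $h(k_1)$ lies strictly between the obstacles, there is $Y\in\mathcal B(k_1)$ with $p_Y(k_1)=h(k_1)$. Choose $b>0$ with $[Y-b,Y+b]\subset\mathcal B(k_1)$, and $b<|Y|$ if $Y\ne0$. Choose $\varepsilon>0$ and a disc $\mathbb D$ centered at $k_1$ such that $|k|\le(1-2\varepsilon)|u(s)|$ for $k\in\mathbb D$, $|s-Y|\le b$. If $k_1\neq0$, we also require $0\notin\overline{\mathbb D}$. We shall approximate $\cG^Y$ by a matrix that is analytic in $\mathbb D$, and transport it to time $T$.

\emph{Step 1: a monotone quantity.} Let $\zeta=u/|u|$, which is constant on each half-line. For a solution $\psi$ of the $x$-equation with potential $q_n(\cdot,0)$, put $\cQ=\re(\bar\zeta\psi_1\overline{\psi_2})$. We have $(\psi_1\overline{\psi_2})_x=-2\ii\xi\psi_1\overline{\psi_2}+q_n|\psi|^2$. By \eqref{tail} and \eqref{close}, there is a fixed $X_0$ such that for large $n$ and $k\in\mathbb D$,
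\begin{equation}\label{cone}
\cQ_x\ge\varepsilon|u(x/T)|\,|\psi|^2\ge2\varepsilon|u(x/T)|\,|\cQ|,\qquad |x-TY|\le Tb,\quad|x|\ge\lambda X_0 .
\end{equation}
Let $\tilde\psi_\pm$ be the solutions equal to $(\mp\zeta,1)^T$ at $x=T(Y\pm b)$. There $\cQ=\mp\frac12|\tilde\psi_\pm|^2$. Define $\tilde f_\pm$, $\tilde w$ and $\tilde\cG^Y$ at $x=TY$ from $\tilde\psi_\pm$, in the same way as from $\psi_\pm$. The matrix $\tilde\cG^Y$ is meromorphic in $k$ and has the symmetry \eqref{sym}. At a pole, $\tilde\psi_+$ and $\tilde\psi_-$ are proportional.

\emph{Step 2: $\tilde\cG^Y$ has no pole in $\mathbb D$ for large $n$.} If $Y\ne0$, this is clear, because $\cQ$ cannot increase from a positive to a negative value. Let $Y=0$, and suppose that $k_n\in\mathbb D$ are poles along a subsequence. In the original variable we obtain solutions $\psi^{(n)}$ on $[-bL,bL]$, with potential $q_0^{(n)}$ and spectral parameter $\lambda k_n\to0$, that satisfy both boundary conditions. Normalize them by $|\psi^{(n)}(0)|=1$. They are bounded on $[-X_0,X_0]$. By \eqref{cone}, $\cQ<0$ on $[X_0,bL]$ and $\cQ>0$ on $[-bL,-X_0]$. Integrating \eqref{cone}, we obtain
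\[
|\cQ(\pm X)|+\int_{X\le|x|\le bL}|x|^{-a}|\psi^{(n)}|^2\dd x\le C\e^{-c_1X^{1-a}},\qquad X_0\le X\le bL .
\]
Hence a subsequence of $\psi^{(n)}$, extended by zero, converges locally uniformly and in $L^2$ to a nonzero solution $\psi^\infty\in H^1$ of $\psi_x=Q_0\psi$. Thus $q_0$ is exceptional. Next integrate the identity
\[
\big((\psi^\infty)^\dagger\sigma_3\psi^{(n)}\big)_x=-\ii\lambda k_n(\psi^\infty)^\dagger\psi^{(n)}+(\psi^\infty)^\dagger\sigma_3(Q_0^{(n)}-Q_0)\psi^{(n)}
\]
over $[-bL,bL]$. At the endpoints $|\psi^{(n)}|^2=2|\cQ|$. We get $\lambda|k_n|\le C\e^{-c_1L^{1-a}}+o(\lambda)$, so $k_n\to0$. By the choice of $\mathbb D$, this forces $k_1=0$. Then $h(0)=p_0(0)=0$, which contradicts the hypothesis.

\emph{Step 3: approximation.} Let $k\in\mathbb D\cap\C_+$, and let $\phi$ be the solution in \eqref{weyl} for the interval $[TY,T(Y+b)]$. On the right half of this interval, \eqref{cone} and $|\phi|\ge1$ give
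\[
C|\phi|^2\ge\cQ_x\ge c_1(1+|\cQ|).
\]
So $\int|\phi|^2\ge\e^{c_1T}$ for large $n$, and $|f_+^Y-\tilde f_+|\le\e^{-c_1T}/\eta$. The same holds for $f_-$. The proof of Lemma \ref{wlem} gives $|\tilde f_\pm|\le\e^{-2\eta Tb}+T^C/\eta$, and then the second bound in \eqref{wb} for $\tilde w$. Therefore there is $c_2>0$ with
\[
\|\cG^Y-\tilde\cG^Y\|\le\e^{-2c_2T}\eta^{-3}\quad\text{in }\mathbb D\cap\C_+ .
\]

\emph{Step 4: transport.} Since $H-p_Y$ vanishes at $k_1$, by \eqref{hart} we can shrink $\mathbb D$ so that $\|U_Y\|^2\le\e^{c_2T}$ in $\mathbb D$. We have $\cG=U_Y\cG^YU_Y^{-1}$. The matrix $\tilde\cG=U_Y\tilde\cG^YU_Y^{-1}$ is analytic in $\mathbb D$, has the symmetry \eqref{sym}, and satisfies $\|\cG-\tilde\cG\|\le\e^{-c_2T}\eta^{-3}$ for $\eta>0$. By \eqref{wb} and the symmetry, $\|\tilde\cG\|\le C|\eta|^{-3}$ in $\mathbb D$. By (F1), these matrices form a normal family near $k_1$. So the limit of $\cG$ continues analytically, with the symmetry \eqref{sym}. On the real axis this symmetry says that $\re D=0$ and $g_+=-\overline{g_-}$.
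\end{proof}

\subsection{Asymptotics for $q(x,t)$}

\begin{proof}[Proof of Theorem \ref{profile}]
Only finite $y$ remains. Along a subsequence, $q_n(Ty_n+\cdot,T)$ converges weak-$*$ in $L^\infty$ to some $v$. Let $z_n\to z$. The functions $f_\pm$ at $(Ty_n+z_n,T)$ converge to the Weyl functions of $v$ at $z$. Since $y_n+z_n/T\to y$, Propositions \ref{band} and \ref{gap} apply to them. By Proposition \ref{obst} and Lemma \ref{waves}, $v$ has the stated form, and its distribution $J^v(z;\cdot)$ has compact support and total integral $-\pi v(z)$.

The stationary points converge to $-y/4$. So for each large $\Lambda$, (F2) gives $\int\chi_\Lambda J\to-\pi v(z)$. By \eqref{local}, $q_n(Ty_n+z_n,T)\to v(z)$. As $z_n\to z$ was arbitrary, the convergence is locally uniform. Finally, \eqref{close} transfers it to $q$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
In both \eqref{plane} and \eqref{sn} we have $\sup|v|=\frac12|\R\setminus\Sigma(y)|>0$. Theorem \ref{profile} at a fixed $y$ gives the lower bounds for $t^\gamma\|q(\cdot,t)\|_{L^\infty}$. Applied at points where $|q(\cdot,t_n)|$ is nearly maximal, it gives the upper bound.

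If $|A_\pm|=A$, uniqueness gives $h_{-y}(k)=-h_y(-\bar k)$, so $y_-=-y_+$. Thus $y=0$ lies in Region I, and $e_1=-e_2$ there. Put
\[
I_p=\int_0^1s^p\sqrt{1-s^2}\dd s=\frac{\sqrt\pi\,\Gamma(\frac{p+1}2)}{4\,\Gamma(\frac p2+2)} .
\]
Then $ab_+=A^{1/a}I_{\beta-1}$, and \eqref{ends} becomes $2(1+a)I_\beta\,e_2^{\beta+2}=A^{1/a}I_{\beta-1}$. Since $\beta+2=1/\gamma$ and $|v|=e_2$, this is \eqref{center}.
\end{proof}

\appendix
\section{Analysis of the obstacle problem}

Here we prove Proposition \ref{obst}. Existence follows from Proposition \ref{growth}, applied to any datum satisfying \eqref{tail}.

\emph{Comparison.} Let $h,\tilde h$ be solutions for parameters $y\ge\tilde y$. A real point where $h>\tilde h$ lies outside $\Sigma_+$ and outside $\tilde\Sigma_-$. So $h-\tilde h=H-\tilde H+(y-\tilde y)|\eta|$ is subharmonic wherever it is positive, and therefore $h\le\tilde h$. This proves uniqueness, and shows that $\Sigma_+(y)$ increases and $\Sigma_-(y)$ decreases with $y$. If $y>\tilde y$, then $h-\tilde h$ is subharmonic and nonconstant near $0$. Hence $h(0)<\tilde h(0)$.

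\emph{Contact at infinity.} Near a real point $k_1\neq0$, let $\Phi$ be the analytic continuation of the lower obstacle. Fix $\tilde y$, and let $y\ge\tilde y$ and $|k_1|\ge2$. On the square $|\xi-k_1|\le1$, $|\eta|\le1$ we have $h_y-\re\Phi\le C_2$, where $C_2>0$ depends on $\tilde y$ but not on $y$ or $k_1$. If $y+4k_1\ge2C_2+4$, then
\[
H-\re\Phi-C_2\big((\xi-k_1)^2-\eta^2\big)\le C_2\big((1-|\eta|)^2-(\xi-k_1)^2\big).
\]
The left side is thus nonpositive on the boundary of the square. It is also nonpositive on $\Sigma_+$, and subharmonic elsewhere. So it is nonpositive at $k_1$, which means $k_1\in\Sigma_+$. There is a symmetric statement for $\Sigma_-$. In particular $[C,\infty)\subset\Sigma_+$ and $(-\infty,-C]\subset\Sigma_-$, locally uniformly in $y$, and $\mp2\in\Sigma_\pm(y)$ when $\pm y$ is large.

For $y>\tilde y$ in a bounded set, $\tilde H-H-(y-\tilde y)|\im\sqrt{k^2-C^2}|$ now vanishes at infinity and is subharmonic wherever it is positive. Hence
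\begin{equation}\label{lip}
0\le h_{\tilde y}-h_y\le C(y-\tilde y)\quad\text{on }\R .
\end{equation}

\emph{Local structure.} We use a reflection argument that goes back to Lewy \cite{Le}. Let $\cH$ be analytic in $\C_+$ with real part $H$. Locally, $\cH'$ is a Cauchy integral of a bounded function plus an analytic function. So it is locally of Hardy class $H^2$, with boundary values $h'-\ii\mu$. Let $k_1\in\Sigma$, and let $\Phi$ continue the obstacle touched at $k_1$. Almost everywhere near $k_1$, either $\mu=0$ or $h'=\Phi'$. Thus $(\cH'-\Phi')^2$ is locally of class $H^1$ with real boundary values, and it continues analytically across $\R$. It is not identically zero, since $\cH'$ is unbounded along the imaginary axis.

On each side of $k_1$ it therefore has a fixed sign. If the sign is negative, then $\mu\ne0$ and that side lies in $\Sigma$. If it is positive, then $h-\Phi$ is strictly monotone and that side misses $\Sigma$. It follows that $\cH'$ is continuous up to $\R$, that $\mu$ has only isolated zeros on $\Sigma$, and that
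\[
\R\setminus\Sigma=\bigcup_{j=1}^\nu(e_{2j-1},e_{2j}),\qquad e_{2j}\le e_{2j+1},\qquad1\le\nu<\infty .
\]
Moreover, $\cH'$ continues analytically across $\R$ except at the endpoints of nondegenerate components of $\Sigma$. At such a point $e_j$ we have $\cH''=O(|k-e_j|^{-1/2})$.

\emph{Number of gaps.} Put $R=\prod_{j=1}^{2\nu}(k-e_j)$, with $\sqrt R$ asymptotic to $k^\nu$, and $W=k\cH'+\beta\cH$. By homogeneity of the obstacles, $\re W=\xi h'+\beta h$ vanishes on $\Sigma$. In the gaps $W'$ is real, and in the interior of $\Sigma$
\[
W'=-\ii\operatorname{sgn}(\xi)|\xi|^{-\beta}\big(|\xi|^{1+\beta}\mu\big)' .
\]
Hence $\Pi=-\ii\sqrt R\,W'$ is real on $\R$ and extends to an entire function. Since $h$ is bounded, $\cH'=\ii(y+4k)+O(1/\eta)$ and $\cH''=4\ii+O(1/\eta^2)$. By (F1), $\Pi$ is a polynomial of degree $\nu+1$, with leading coefficient $4(2+\beta)$.

By Rolle's theorem for $\re W$, the polynomial $\Pi$ has a zero in each gap. It also has a zero in each of the $\nu-1$ bounded components of $\Sigma$. For an interval this is Rolle's theorem for $|\xi|^{1+\beta}\mu$. For a single point it holds because $\sqrt R$ vanishes there and $W'$ is bounded. Thus $2\nu-1\le\nu+1$, that is, $\nu\le2$.

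If $\nu=2$, these three zeros are simple and there are no others. Then $\re W>0$ on $(e_1,e_2)$ and $\re W<0$ on $(e_3,e_4)$. Since
\begin{equation}\label{hW}
(|\xi|^\beta h)'=\operatorname{sgn}(\xi)|\xi|^{\beta-1}\re W,
\end{equation}
the function $|\xi|^\beta h$ decreases across the gap that does not contain $0$. So $[e_2,e_3]$ lies in $\Sigma_+\cap\R_-$ or in $\Sigma_-\cap\R_+$.

Let $\mathcal Y_\pm=\{y:\Sigma_\pm(y)\cap\R_\mp\ne\emptyset\}$. Then $\nu=2$ exactly on $\mathcal Y_+\cup\mathcal Y_-$. These sets are disjoint, as otherwise $\nu\ge3$. They are nonempty half-lines by the first two steps, and closed by \eqref{lip}. Hence $\mathcal Y_-=(-\infty,y_-]$ and $\mathcal Y_+=[y_+,\infty)$ with $y_-<y_+$. Let $k_1\in\Sigma_+(y_+)\cap\R_-$ and $y>y_+$. Then $H_y-H_{y_+}\le-(y-y_+)|\eta|$, with equality at $k_1$. So $\mu(k_1)<0$ for the parameter $y$, and $e_2<e_3$. The case $y<y_-$ is symmetric.

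\emph{One gap.} If $\nu=1$, then $\im W$ is constant on the gap. We choose the additive constant in $\cH$ so that it is zero. Then $W/(\ii\sqrt R)$ is real on $\R$ and bounded near $e_1,e_2$, so it is a polynomial. The expansion $W=\ii\big(2(2+\beta)k^2+(1+\beta)yk\big)+o(k)$ along the imaginary axis gives
\[
W=\ii a^{-1}\big[y+(1+a)(2k+e_1+e_2)\big]\sqrt R .
\]
On the gap $\sqrt R=\ii|R|^{1/2}$. The function $|\xi|^\beta h$ equals $b_-$, $0$, $-b_+$ at $e_1$, $0$, $e_2$. Integrating \eqref{hW} gives \eqref{ends}. \qed

\section{The limiting spectral problem}

The computations below are classical in finite-gap theory, see \cite{Ka}. We include them in the form that we need.

\begin{lemma}\label{poly}
Let $f_\pm$ be analytic in $\C_+$ with $|f_\pm|\le\min(1,M/\eta)$. Let $0\le\nu\le2$, and let $(e_{2j-1},e_{2j})$, $1\le j\le\nu$, be disjoint bounded intervals. Suppose that their points are of gap type, and that all other real points outside a discrete set are of band type. Put $R=\prod_{j=1}^{2\nu}(k-e_j)$. Then
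\[
\sqrt R\,D=\fd,\qquad\sqrt R\,g_+=\fp,\qquad\sqrt R\,g_-=\fp^*,\qquad\fd^2-4\fp\fp^*=R,
\]
where $\fd$ is a real monic polynomial of degree $\nu$, and $\fp$ is a polynomial of degree less than $\nu$. In particular, $g_\pm=0$ if $\nu=0$.
\end{lemma}
\begin{proof}
Define $\fd=\sqrt RD$ and $\fp=\sqrt Rg_+$ in $\C_+$, and $\fd=(\sqrt RD)^*$ and $\fp=(\sqrt Rg_-)^*$ in $\C_-$. The root $\sqrt R$ is imaginary in the gaps and real elsewhere on $\R$. So outside a discrete set the distributional boundary values from the two sides agree, and $\fd,\fp$ are analytic there.

As in Lemma \ref{wlem}, $|\fd|+|\fp|\le C|R|^{1/2}(1+1/|\eta|)$. Let $k_1$ be a point of the discrete set, and let $j$ be the order of $R$ at $k_1$. By (F1), $|\fd|+|\fp|\le C|k-k_1|^{j/2-1}$ near $k_1$. If $j\ge1$, the singularity is removable. If $j=0$, then $D$ has at most a simple pole, with real residue. The residue vanishes because $\re D>0$ in $\C_+$. The identity $4|\fp|^2=\fd^2-R$ on $\R$ then shows that $\fp$ has no pole. Thus $\fd$ and $\fp$ are entire, and by (F1) they are polynomials. Their degrees follow from $D\to1$ and $g_\pm\to0$ as $\eta\to\infty$.
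\end{proof}

\begin{lemma}\label{waves}
Let $v\in L^\infty(\R)$, and suppose that its Weyl functions at every $z$ satisfy the hypotheses of Lemma \ref{poly} with the same $e_j$. Then, after modification on a null set, $v$ satisfies \eqref{plane} if $\nu=1$, and \eqref{ode}--\eqref{sn} if $\nu=2$. The distribution $J^v=g_+-\overline{g_-}$ has compact support and total integral $-\pi v(z)$.
\end{lemma}
\begin{proof}
By \eqref{ric}, the coefficients of $\fp$ are Lipschitz in $z$, and
\begin{equation}\label{pz}
\fp_z=-2\ii k\fp+v\fd .
\end{equation}
The terms of degree $\nu$ give $2\ii\fp=vk^{\nu-1}+\cdots$, so $v$ may be taken continuous. The distribution $J^v$ is the jump across $\R$ of $\fp/\sqrt R$. This function is analytic off $[e_1,e_{2\nu}]$ and equals $v/(2\ii k)+O(k^{-2})$ at infinity, which proves the last assertion.

If $\nu=1$, then $\fd^2-|v|^2=R$ gives $\fd=k-\frac12(e_1+e_2)$ and $|v|=\frac12(e_2-e_1)$. Equation \eqref{pz} becomes $v'=-\ii(e_1+e_2)v$.

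If $\nu=2$, put $\rho=|v|^2$. The identity $\fd^2-4\fp\fp^*=R$ and the linear terms of \eqref{pz} give
\[
\fd=k^2-\tfrac12s_1k+\tfrac12\big(s_2-\tfrac14s_1^2+\rho\big),\qquad 2\ii\fp=vk-\tfrac12s_1v+\tfrac\ii2v' .
\]
The constant term of \eqref{pz} is then \eqref{ode}. Shifting the $e_j$ by $-s_1/4$ and multiplying $v$ by $\e^{\ii s_1z/2}$, we may assume $s_1=0$. The two lowest coefficients of $R$ give $\im(\bar vv')=-s_3$ and $|v'|^2=(\rho+s_2)^2-4s_4$. Together with \eqref{ode}, this yields
\[
(\rho')^2=4\mathcal C(\rho),\qquad\rho''=2\mathcal C'(\rho),\qquad\mathcal C(\rho)=\rho^3+2s_2\rho^2+(s_2^2-4s_4)\rho-s_3^2 .
\]
The polynomial $\mathcal C$ is the resolvent cubic of $R$, and its roots are $\rho_1<\rho_2\le\rho_3$. The bounded solutions of these two equations are exactly the functions \eqref{sn}.
\end{proof}

\end{document}
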